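\documentclass[12pt,a4paper]{amsart}
\usepackage{a4wide,amssymb,amsmath,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\scL}{\mathscr{L}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\grad}{\operatorname{grad}}

\title{The BPS spectrum of a complex integrable system}
\author{Claude}
\date{Autonomous unpublished manuscript}
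\subjclass[2020]{14H70, 14N35, 14D07, 32D15}

\begin{document}

\begin{abstract}
Kontsevich and Soibelman (2008) proposed that the base of a complex integrable system carries Donaldson--Thomas type invariants, generated from the vanishing cycles by wall-crossing. Their construction depends on finiteness assumptions about attractor flow trees. We prove, without these assumptions, that the wall-crossing structure exists and is unique on any complete base with local central charges and nodal degeneration in codimension one. The dimension, and the singular fibres in higher codimension, are arbitrary. The theorem applies to the generalised Hitchin system of every semi-simple group.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The base of an algebraic completely integrable system is, away from the discriminant, an integral special K\"ahler manifold (\cite{freed}). Its local geometry is governed by the Donagi--Markman cubic (\cite{dm}). For Hitchin systems the cubic is a logarithmic derivative of the discriminant. This was shown by Balduzzi and Pantev (\cite{balduzzi}), and for meromorphic Higgs fields by Bruzzo and Dalakov (\cite{bd}). In type $A$ its derivatives are also known (\cite{bh}).

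Much of the interest in this geometry comes from Seiberg--Witten theory, where the base is the Coulomb branch of an $N=2$ field theory (\cite{dw}). The action variables $Z_\gamma$ then give the masses $|Z_\gamma|$ of the BPS particles. They do not say directly \emph{which} particles exist. The poles of the cubic record only those that become massless along the discriminant. It is a basic question whether these determine all the others.

Kontsevich and Soibelman proposed an affirmative answer in \cite[Section 2.7]{ks08} and developed it in \cite{ks14}. One follows the gradient flow of $|Z_\gamma|$, lets it split on walls of marginal stability as in \cite{denef}, and sums over the trees that end on the discriminant. The result should be a \emph{wall-crossing structure} on the base. They expected this to work for a large class of systems, including Hitchin's, but the finiteness and compactness of the trees had to be assumed (see also \cite{wang}). The difficulty lies at the singular strata of the discriminant. There mutually non-local particles become massless together, infinitely many charges can have arbitrarily small mass, and an induction on the mass has no first step.

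Over a one-dimensional base these strata are absent, and the construction goes back to \cite{ks06}; see also \cite{lin}. For $SL_2$ Hitchin systems one can count geodesics on the curve instead (\cite{gmn1,bs,haiden}), and spectral networks (\cite{gmn2}) are the proposed substitute in type $A$. The algorithm of \cite{gs} works in any dimension, but starts from a polyhedral decomposition. For general integrable systems there is a conjectural Floer-theoretic description (\cite{bousseau}), but we know of no existence or uniqueness theorem. We prove both here.

Let $B$ be a connected complex manifold of dimension $r$, let $\Delta\subset B$ be a hypersurface, and let $S$ be an analytic subset of codimension at least two containing $\Delta^{sing}$. On $B^0=B\setminus(\Delta\cup S)$ we are given the \emph{period lattice} $\Lambda\subset T^\vee B^0$. This is a local system of full lattices of closed holomorphic $1$-forms, with a flat integral skew form $\langle\ ,\ \rangle$ polarising the tori $T_b^\vee B/\Lambda_b$. A \emph{frame} is a symplectic basis $(dA,dA^D)$ of $\Lambda_\QQ$. In a frame $dA^D=\tau\,dA$ with $\tau$ in the Siegel upper half space, and the special K\"ahler metric is $g=dA^*\,Y\,dA$, where $Y=\im\tau$. We impose three conditions.

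\begin{itemize}
\item[(N)] Near each point of $\Delta\setminus S$ there is a frame such that $A_1,\dots,A_r$ are holomorphic coordinates, $\Delta=\{A_1=0\}$, $dA_1$ is primitive in $\Lambda$, and
\[
\tau=\frac{\kappa}{2\pi i}\log A_1\cdot E_{11}+\text{holomorphic},\qquad \kappa\in\QQ_{>0}.
\]
\item[(Z)] Every point of $B$ has a neighbourhood $U$ with a \emph{central charge}, that is, a homomorphism $Z:\Lambda\to\cO$ of sheaves on $U\cap B^0$ with $d\circ Z=\mathrm{id}$.
\item[(C)] There is a complete Hermitian metric $h$ on $B$ in which every non-zero element of $\Lambda$ has length at least $1$.
\end{itemize}
Condition (N) is the $A_1$-singularity assumption of \cite[Section 4.5]{ks14}, with a multiplicity allowed. Under it the polar part of the Donagi--Markman cubic is $\kappa\,dA_1^3/2\pi iA_1$.

A \emph{system of charges} is a local system of groups $\Gamma\subset\cO_{B^0}$ with $d\Gamma\subset\Lambda$ which contains the functions $A_1$ of (N). We write $Z_\gamma$ for the charge $\gamma$ viewed as a function, and $\delta$ for the \emph{vanishing charge}, $Z_\delta=A_1$. One may take for $\Gamma$ all primitives of periods, or the image of a global central charge if there is one. Finally, we fix the sign $\eps$ in the Lie algebra of the torus (Section \ref{wcs}). The value $\eps=1$ is always allowed, and $\eps=-1$ is allowed if all the $\kappa$ are integers.

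\begin{thma}
Assume \textup{(N)}, \textup{(Z)} and \textup{(C)}, and let $\Gamma$ be a system of charges. Then $B$ carries exactly one wall-crossing structure $\{a_b(\gamma)\in\QQ:\ b\in B^0,\ \gamma\in\Gamma_b\}$, in the sense of Section \ref{definition}, whose initial values along $\Delta\setminus S$ are
\[
a(\pm j\delta)=\kappa\,\frac{(-\eps)^j}{j^2},\qquad j\geq 1 .
\]
It has the support property: locally on $B^0$ there is a constant $C$ such that $|dZ_\gamma|_g\leq C|Z_\gamma|$ wherever $a(\gamma)\neq0$. If $\eps=-1$, the BPS indices defined by
\[
a_b(\gamma)=\sum_{k|\gamma}k^{-2}\,\Omega_b(\gamma/k)
\]
are integers for $b$ outside a countable union of real hypersurfaces.
\end{thma}

\begin{thmb}
Conditions \textup{(N)}, \textup{(Z)} and \textup{(C)}, and hence the conclusions of Theorem A, hold in the following cases.
\begin{enumerate}
\item The generalised Hitchin system of a semi-simple group $G$, a curve $X$ and a divisor $D\geq0$ with $\deg K_X(D)\geq3$, restricted to any symplectic leaf of maximal rank whose cameral covers are unramified over $D$. The divisor may be zero or non-reduced.
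\item A projective morphism $\pi:M\to B$ from a holomorphic symplectic manifold onto a manifold, with connected Lagrangian fibres and unipotent monodromy in codimension one. Here $B$ is either compact, or is $\CC^r$ with a $\CC^\times$-action of positive weights which lifts to $M$ and gives the symplectic form positive weight.
\end{enumerate}
\end{thmb}

Theorem A imposes no condition on $a$ along $S$. Thus the spectrum near an Argyres--Douglas point, or any worse singularity, is forced by the codimension one data. We do not prove that the set of attractor trees is finite, and we do not compare $a$ with the invariants of a Calabi--Yau category.

The proof replaces trees by analytic continuation. We regard $a$ as defined on a Hartogs domain $\{|Z_\gamma(b)|<u(b)\}$ and enlarge the weight $u$. New values of $a$ satisfy linear equations, which are uniquely solvable provided that the critical points of $|Z_\gamma|-u$ have index at least two. As $Z_\gamma$ is holomorphic, this follows, for all $\gamma$ at once, from a condition on the Levi form of $\log u$. The bumping method of Andreotti and Grauert (\cite{ag}) then removes the strata of codimension at least three. In codimension two the Levi form is one eigenvalue short. The missing eigenvalue comes from the convexity of the real potential of the special K\"ahler metric. Our treatment of $\Delta\setminus S$ rests on the focus-focus identity of \cite{ks06} and the semi-primitive wall-crossing formula of \cite{denefmoore}.

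The paper is organised as follows. In Section \ref{special} we study the potentials of $g$ near an arbitrary point of $B$. In Section \ref{wcs} we define wall-crossing structures and describe their germs. Section \ref{continuation} contains the continuation principle, and in Section \ref{strata} we use it to remove $S$. Theorems A and B are proved in Section \ref{proof}.

\subsection*{Notation and conventions}
We put $B'=B\setminus S$. Points of $B^0$ are \emph{regular} and points of $\Delta\setminus S$ are \emph{nodal}. The \emph{mass} and \emph{phase} of a charge are $|Z_\gamma|$ and $\arg Z_\gamma$, and $\langle\gamma,\gamma'\rangle=\langle dZ_\gamma,dZ_{\gamma'}\rangle$. Near a nodal point we write $z=Z_\delta$ and $n(\gamma)=\kappa\langle\delta,\gamma\rangle$, so that
\begin{equation}\label{nodal}
Z_\gamma=\frac{n(\gamma)}{2\pi i}\,z\log z+\text{holomorphic}.
\end{equation}
The monodromy is $\gamma\mapsto\gamma+n(\gamma)\delta$, so $n(\gamma)\in\ZZ$. We label charges near a nodal point $q$ by choosing a branch of $\log z$; the value $Z_\gamma(q)$ is independent of the branch. We abbreviate plurisubharmonic to psh and write $u_+=\max(u,0)$.

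\section{The special K\"ahler potentials}\label{special}

\subsection{Charts}\label{charts}
A \emph{chart at $p\in B$} is a generically finite holomorphic map $\nu$ from a polydisc to $B$, with $\nu(0)=p$, which sends $\{t_1\cdots t_r\neq0\}$ into $B^0$ and makes the monodromy of $\Lambda$ unipotent. By Hironaka's theorem and the monodromy theorem, every sequence tending to $p$ has a subsequence which lifts to a sequence tending to $0$ in some chart. So estimates near $p$ can be checked in charts.

By the nilpotent orbit theorem (\cite{schmid}) in weight one, a chart admits a frame in which $dA$ is single valued and
\[
\tau=\sum_j\frac{\log t_j}{2\pi i}N_j+\tau_0(t).
\]
Here $\tau_0$ is holomorphic and the $N_j$ are rational, symmetric and positive semi-definite. With $L_j=-\log|t_j|$, we have near $0$
\begin{equation}\label{Y}
c\Big(1+\sum L_jN_j\Big)\leq Y\leq C\sum L_j .
\end{equation}

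\subsection{The two potentials}
Let $V=\Lambda_\RR^\vee$, with the symplectic form given in a frame by $\omega((v,v^D),(w,w^D))=v\cdot w^D-v^D\cdot w$. A central charge is a section $Z=(A,A^D)$ of $V\otimes\cO$. For a phase $\theta$ write $e^{-i\theta}Z=y+ix$. Both $x$ and $y$ are local diffeomorphisms to $V$, and $g=\omega(dy,dx)$. Put
\[
P=A^D-\tau A,\qquad K=\omega(y,x)=A^*YA+\im(A^*P),\qquad dQ=\omega(Z,dZ)=-P\cdot dA .
\]
Then $dP=-d\tau\,A$, and $K$ is a K\"ahler potential for $g$ which does not depend on $\theta$. The real potential
\[
\varphi_\theta=\tfrac12\big(K+\im(e^{-2i\theta}Q)\big)\qquad\text{satisfies}\qquad d\varphi_\theta=\omega(y,dx),
\]
so its Hessian in the coordinates $x$ is $g$.

At a nodal point, compatibility with the monodromy forces $Z(dA_1)=z$. Hence $P$ and $Q$ are holomorphic there, and by Hartogs' theorem $Q$ is holomorphic on any ball on which $Z$ is defined. Moreover
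\begin{equation}\label{rho}
K=\varrho+\text{smooth},\qquad \varphi_\theta=\tfrac12\varrho+\text{smooth},\qquad \varrho=-\frac{\kappa}{2\pi}|z|^2\log|z| .
\end{equation}
In particular $K$ and $\varphi_\theta$ are $C^1$ at nodal points. The matrix $Y^{-1}$ extends continuously to nodal points, where it is positive semi-definite.

\begin{lemma}\label{limit}
Let $Z$ be a central charge near $p\in B$.
\begin{enumerate}
\item Near $p$ we have $g\geq ch$, and $K$ extends to a continuous strictly psh function.
\item There is a flat section $\zeta(p)$ of $V_\CC$ near $p$ with the following property. In every chart at $p$, the functions $A$ and $P$ attached to $Z^p=Z-\zeta(p)$ are holomorphic, and near $0$ we have $\{A=0\}=\nu^{-1}(p)\subset\{P=0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Recall that psh functions extend across analytic sets of codimension two (\cite{gr}). If $f$ is holomorphic near $p$ and $df=w\cdot dA$, then
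\[
|df|_g^2=w^*Y^{-1}w=\sup_v\,(2\re v^*w-v^*Yv)
\]
is psh on $B^0$ and continuous at nodal points. It is therefore bounded near $p$, which gives $g\geq ch$. For the same reason $K$ extends to a strictly psh function.

In a chart, the Levi form of the psh function $K\circ\nu$ dominates $c|dA|^2$, by \eqref{Y}. So $dA$ is square integrable, and $A$ is holomorphic. The function $P$ is single valued, so $dP=-d\tau\,A$ has no residues. Thus $N_jA$ vanishes on $\{t_j=0\}$ and $P$ is holomorphic. It follows that $K\circ\nu$ is continuous, and hence so is $K$.

The function $K\circ\nu-c|A|^2$ is psh and $K\circ\nu$ is constant on $\nu^{-1}(p)$. Hence $A$ is constant along every curve in $\nu^{-1}(p)$. The limit of $Z$ at $0$ is monodromy invariant, because $N_jA(0)=0$. After subtracting it, both $A$ and $dP=-d\tau\,A$ vanish along $\nu^{-1}(p)$, and so does $P$. The limit of $Z$ is therefore locally constant along the fibre over $p$ of a resolution. This fibre is compact, so the limit defines a flat section $\zeta(p)$ near $p$. Finally, along a curve in $\{A=0\}$ the strictly psh potential of $Z^p$ vanishes, so $\nu$ contracts the curve.
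\end{proof}

Let $K^p$, $Q^p$ and $\varphi^p_\theta$ be the functions attached to $Z^p$, with $Q^p(p)=0$. Note that $K^p=\varphi^p_\theta+\varphi^p_{\theta+\pi/2}$.

\begin{lemma}\label{positive}
There is an integer $N$ such that, in local coordinates, $\varphi^p_\theta(b)\geq|b-p|^N$ for all $\theta$ and all $b$ near $p$.
\end{lemma}

\begin{proof}
After further blowing up we may work in a chart where $A=t^mA_0$, with $t^m$ a monomial and $A_0(0)\neq0$. Choose $j$ with $m_j>0$. By Lemma \ref{limit}, $P$ and $Q^p$ vanish on $\{t_j=0\}$. Integrating $dP=-d\tau\,A$ and then $dQ^p=-P\cdot dA$ in the variable $t_j$ gives
\[
P=-\frac{N_jA}{2\pi i\,m_j}+O(|t_j||A|),\qquad Q^p=\frac{A\cdot N_jA}{4\pi i\,m_j}+O(|t_j||A|^2).
\]
By \eqref{Y}, $|A\cdot N_jA|\leq A^*N_jA\leq A^*YA/cL_j$. So $A^*P$ and $Q^p$ are $o(A^*YA)$, and
\[
\varphi^p_\theta=(\tfrac12+o(1))A^*YA\geq c'|A|^2 .
\]
The coordinates of $\nu(t)-p$ vanish on $\{t^m=0\}$, so a power of each is divisible by $t^m$.
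\end{proof}

\section{Wall-crossing structures}\label{wcs}

\subsection{Definition}\label{definition}
We use symbols $e_\gamma$, $\gamma\in\Gamma$, with
\[
e_\gamma e_{\gamma'}=\eps^{\langle\gamma,\gamma'\rangle}e_{\gamma+\gamma'},\qquad [e_\gamma,e_{\gamma'}]=\langle\gamma,\gamma'\rangle\, e_\gamma e_{\gamma'} .
\]
Charges with $dZ_\gamma=0$ never occur in a bracket, and we discard them. Given numbers $a_b(\gamma)$ for charges whose values $Z_\gamma(b)$ lie in an open half-plane, their \emph{ordered product} is
\[
\prod_\ell\exp\Big(\sum_{Z_\gamma(b)\in\ell}a_b(\gamma)e_\gamma\Big),
\]
where the phases of the rays $\ell$ increase from left to right. In a pronilpotent graded Lie algebra supported in such a half-plane, every group element is an ordered product in exactly one way (\cite[Section 2]{ks08}).

A \emph{weight} on an open set $U\subset B'$ is a locally Lipschitz function $u:U\times S^1\to[0,\infty)$. We put
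\begin{gather*}
F_\gamma(b)=|Z_\gamma(b)|-u(b,\arg Z_\gamma(b)),\\
D(u)=\{(b,\gamma):\ b\in U\cap B^0,\ Z_\gamma(b)\neq0,\ F_\gamma(b)<0\}.
\end{gather*}
When we work near a nodal point, a pair $(b,\gamma)$ is called \emph{unaligned} if $Z_\gamma(b)/z(b)\notin\RR$. When we work near a regular point, every pair counts as unaligned.

A \emph{structure below $u$} is a function $a:D(u)\to\QQ$ with the following properties.
\begin{itemize}
\item[(W1)] Each $q\in U$ has a neighbourhood over which only finitely many charges $\gamma$ occur in unaligned pairs with $a\neq0$, and these charges have $Z_\gamma(q)\neq0$.
\item[(W2)] Near each nodal point, $a(\pm j\delta)=\kappa(-\eps)^j/j^2$ wherever it is defined.
\item[(W3)] Let $(q,\gamma)\in D(u)$. For $b$ near $q$, form the ordered product of the $a_b(\gamma')$ with $Z_{\gamma'}(q)\in(0,1]\cdot Z_\gamma(q)$. The coefficient of $e_\gamma$ in its logarithm is independent of $b$.
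\end{itemize}
A \emph{wall-crossing structure on $B$} is a function which is a structure below every constant on $B'$.

Condition (W3) is the Kontsevich--Soibelman formula. Condition (W1) says that the spectrum of bounded mass is locally finite, and that only vanishing charges become massless on $B'$. Applying (W3) with a general $b$, we see that a structure near a nodal point is determined by its values on unaligned pairs. It can be non-zero on another pair only if the charge is a sum of charges from (W1) and multiples of $\delta$, all of the same phase.

The \emph{standard structure} near $q\in B'$ has the values (W2) and is zero otherwise. Every structure is standard near $q$ for small masses.

\subsection{Local models}
Fix $q\in B'$. Let $\xi=\sum_\theta\xi_\theta$ be a finite rational combination of symbols $e_\gamma$ with $Z_\gamma(q)\neq0$, grouped by the phase $\theta$ of $Z_\gamma(q)$. If $q$ is regular, we define the \emph{model} $a^\xi$ by writing each $\exp\xi_\theta$ as an ordered product at $b$.

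Suppose that $q$ is nodal. Put $T_\pm=\exp\sum_{j\geq1}\kappa(-\eps)^je_{\pm j\delta}/j^2$. Then
\begin{equation}\label{Ad}
\Ad(T_+^{-1})e_\gamma=e_\gamma(1+\eps e_\delta)^{n},\qquad \Ad(T_-)e_\gamma=e_\gamma(1+\eps e_{-\delta})^{n},\qquad n=n(\gamma).
\end{equation}
Our convention on $\eps$ gives $\eps^{n(1+\langle\delta,\gamma\rangle)}=1$, and hence the identity of rational functions
\begin{equation}\label{focus}
e_{\gamma+n\delta}(1+\eps e_{-\delta})^n=e_\gamma(1+\eps e_\delta)^n .
\end{equation}
Let $\fh_\theta$ be the Lie algebra of those finite sums $\xi_\theta$ for which $\Ad(T_+^{-1})\xi_\theta$ is again a finite sum. It is graded by $\Gamma/\ZZ\delta$. For $\xi_\theta\in\fh_\theta$ we define the model $a^\xi$ by writing
\begin{align*}
\exp(\xi_\theta)\,T_+&\qquad\text{on }\ -\pi/2\leq\arg z-\theta\leq\pi/2,\\
T_-\exp(\xi_\theta)&\qquad\text{on }\ \pi/2\leq\arg z-\theta\leq3\pi/2
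\end{align*}
as ordered products at $b$. Here we allow power series in $e_\delta$ and in $e_{-\delta}$, respectively. The two prescriptions clearly agree at $\pi/2$. By \eqref{Ad} and \eqref{focus}, the one at $3\pi/2$ is carried to the one at $-\pi/2$ by the monodromy. Replacing $\delta$ by $-\delta$ gives the same class of models.

\begin{lemma}\label{models}
For every constant $m$, a model is a structure below $m$ near $q$. Conversely, given a structure below $u$ near $q$, there is a model which, for each $\eta>0$, agrees with it below $(u-\eta)_+$ on some neighbourhood of $q$.
\end{lemma}

\begin{proof}
We work modulo the terms with $|Z_\gamma(q)|>2m$. If $b'$ is near $b$, then by uniqueness of ordered products the factors at $b'$ with rays near $\ell$ multiply to the factor of $\ell$ at $b$. This is (W3), and (W2) is clear.

Only (W1) at a nodal point needs an argument. Decompose $\fh_\theta$ into three subalgebras according to the sign of $\im(Z_\gamma(b)/z(b))$, which depends only on $\gamma$ modulo $\delta$. Factor $\exp\xi_\theta=g_-g_0g_+$ accordingly. Then
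\[
\exp(\xi_\theta)T_+=g_-\cdot(g_0T_+)\cdot(T_+^{-1}g_+T_+).
\]
The middle factor belongs to the ray of $z$. The logarithms of the other two are finite sums, by the definition of $\fh_\theta$. There are only finitely many patterns of signs, so (W1) holds on the first half-neighbourhood. The second is symmetric.

For the converse at a regular point, take $\xi=\sum a_q(\gamma)e_\gamma$, summed over $F_\gamma(q)<0$, and use (W3). At a nodal point, fix $\theta$. Form the ordered product over the positive multiples of $\delta$ and the charges of phase $\theta$ at $q$, modulo the terms with $|Z_\gamma(q)|\geq u(q,\theta)$. By (W3), each coefficient of its logarithm is constant near $q$ on $|\arg z-\theta|\leq\pi/2$. On the two edges of this region the product has the forms $\exp(\xi_\theta)T_+$ and $T_+\exp(\xi'_\theta)$, where $\xi_\theta$ and $\xi_\theta'$ are finite by (W1). So $\xi_\theta\in\fh_\theta$. On the other half the product is likewise constant, equal to $T_-\exp(\xi_\theta)$. Hence $a=a^\xi$ near $q$ on the unaligned pairs with $F_\gamma(q)<0$, and these determine the remaining values.
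\end{proof}

\subsection{The linear rule}
Near a nodal point, let $n(\gamma)\neq0$. We call $\{z/Z_\gamma\in\RR\}$ the \emph{$\delta$-wall} of $\gamma$. Its \emph{inner side} is $\{n(\gamma)\im(z\overline{Z_\gamma})>0\}$, and the other side is \emph{outer}. These notions depend only on the coset $\gamma+\ZZ\delta$.

\begin{lemma}\label{linear}
Let $a$ and $a'$ be functions on $D(u)$ near $q$ which are structures below $(u-\eta)_+$ for every $\eta>0$. Suppose that, for some $\mu>0$, both are standard for masses $\leq\mu$ and they agree below $(u-\mu)_+$. Then $d=a-a'$ has the following properties on $D(u)$.
\begin{enumerate}
\item If $q$ is regular or $n(\gamma)=0$, then $d(\gamma)$ is locally constant.
\item If $n(\gamma)\neq0$, then $d(\gamma)$ is locally constant off the $\delta$-wall. Near a point of the wall with $\pm z/Z_\gamma>0$, consider the series $\sum_jd(\gamma+j\delta)e_{\gamma+j\delta}$, taken over the ray of $Z_\gamma$ and truncated to $D(u)$. It is multiplied by $(1+\eps e_{\pm\delta})^{|n(\gamma)|}$ on passing from the inner to the outer side.
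\end{enumerate}
\end{lemma}

\begin{proof}
Compare the identities (W3) for $a$ and $a'$. A charge with $d\neq0$ has mass at least $u-\mu$. Within $D(u)$ it can therefore be bracketed only with charges of mass less than $\mu$, that is, with multiples of $\delta$. So $d$ changes only when it is moved past $T_\pm$ in the ordered product, and the change is given by \eqref{Ad}.
\end{proof}

\section{Continuation in the mass}\label{continuation}

\subsection{Admissible weights}
Let $\overline\Gamma$ be the closure of $\Gamma$, whose elements are limits of charges with a common differential. Let $u$ be a weight and $q$ a point. Consider the non-constant $\gamma\in\overline\Gamma$ with $Z_\gamma(q)\neq0$ and $F_\gamma(q)=0$, and with $n(\gamma)=0$ if $q$ is nodal. We say that $u$ is
\begin{itemize}
\item \emph{weakly admissible at $q$} if, for each such $\gamma$, the point $q$ lies in the closure of $\{F_\gamma<0\}$;
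\item \emph{admissible at $q$} if $u$ is $C^1$ and each such $\gamma$ with $dF_\gamma(q)=0$ has this property: in some local coordinates there is a real $2$-plane on whose translates the functions $F_{\gamma+c}$, for small $c\in\CC$, are uniformly strongly concave near $q$.
\end{itemize}
In both definitions we require the same of the weights $su$, $0<s\leq1$.

If $u$ is admissible, then $q$ has arbitrarily small neighbourhoods in which $\{F_\gamma<0\}$ is non-empty and connected. This is clear if $dF_\gamma(q)\neq0$. Otherwise take the product of a disc in the given plane with a much smaller transverse ball. Then $F_\gamma<0$ on the connected set (boundary circle)$\,\times\,$(ball). By concavity, any point can be moved to this set along a segment on which $F_\gamma$ does not increase.

\begin{lemma}\label{boundary}
\begin{enumerate}
\item If $u$ is weakly admissible at $q$, two models which agree below $u$ near $q$ agree below $u+\eta$ near $q$, for some $\eta>0$.
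\item If $u$ is admissible at $q$, every structure below $u$ is, near $q$, the restriction of a model.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) let $d$ be the difference of the two models, below $u+\eta$ with $\eta$ small. In (2) let $d=a-a^\xi$, with $\xi$ from Lemma \ref{models}. Near $q$, and on unaligned pairs, $d$ is supported on finitely many charges, all with $F_\gamma(q)=0$. Lemma \ref{linear} applies to it.

Suppose that $q$ is regular or $n(\gamma)=0$. In (1), $d(\gamma)$ is constant near $q$ and vanishes on $\{F_\gamma<0\}$, so it is zero. In (2), $d(\gamma)$ is constant on the connected set $\{F_\gamma<0\}\setminus\Delta$, and we add $d(\gamma)e_\gamma$ to $\xi$.

Now consider a coset $\gamma+\ZZ\delta$ with $n=n(\gamma)\neq0$. Changing the sign of $\delta$, we may assume $n>0$. Let $\theta=\arg Z_\gamma(q)$, and take $s=\im(e^{-i\theta}z)$ as one of the real coordinates. By \eqref{nodal},
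\[
\partial_sZ_{\gamma'}=\frac{n}{2\pi}e^{i\theta}\log|z|+O(1)
\]
for $\gamma'$ in any finite subset of the coset and for bounded $\arg z$. As $u$ is Lipschitz, these $F_{\gamma'}$ are strictly decreasing in $s$ near $q$. Also $\im(z\overline{Z_\gamma})$ is strictly increasing in $s$. Take a box about $q$ which is much longer in the $s$-direction than in the others. Its upper face lies on the inner side, and there $F_{\gamma'}<0$. By increasing $s$ we see two things. The inner part of $\{F_{\gamma'}<0\}$ is non-empty and connected. A general point of the outer part can be joined to the $\delta$-wall within that part.

So $d(\gamma')$ is a constant $d^{in}(\gamma')$ on the inner side, and by Lemma \ref{linear} these constants determine $d$. In (1) they vanish. In (2) we add $\sum d^{in}(\gamma')e_{\gamma'}$ to $\xi$. This sum lies in $\fh_\theta$ by \eqref{Ad}, because $n>0$.
\end{proof}

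\subsection{Uniqueness}
A \emph{family of weights} on $U\subset B'$ is a continuous non-decreasing family $u_t$, $0\leq t\leq1$, which is independent of $t$ outside a compact set $C\subset U$. It is (weakly) admissible if each $u_t$ is so at every point of $C$.

\begin{proposition}\label{unique}
For a weakly admissible family, two structures below $u_1$ which agree below $u_0$ are equal.
\end{proposition}

\begin{proof}
Fix $s<1$, and let $t$ be the largest parameter for which they agree below $su_t$. Near any $q\in C$ both are restrictions of models below $su_1$, by Lemma \ref{models} and because both are standard for small masses. Lemma \ref{boundary}(1) and the compactness of $C$ show that $t$ can be increased unless $t=1$. Now let $s\to1$.
\end{proof}

For example, a weight whose Lipschitz constant in $b$ is less than $1$, with respect to $h$, is weakly admissible. Indeed, the downward $h$-gradient flow of $|Z_\gamma|$ preserves the phase, and by (C) it decreases $F_\gamma$.

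\subsection{Existence}
We must check that finiteness survives in a limit of weights.

\begin{lemma}\label{closed}
Let $u$ be admissible at $q$. Let $a$ be a function on $D(u)$ which, on a fixed neighbourhood of $q$, is a structure below $(u-\eta)_+$ for every $\eta>0$. Then $a$ satisfies \textup{(W1)} and \textup{(W2)} at $q$.
\end{lemma}

\begin{proof}
Let $\beta$ be a bump function of small support, equal to $1$ near $q$. Since $u\geq0$ is $C^1$, its differential is small where $u$ is small. For small $\mu$ the weights $v=(\min(u,2\mu\beta)-\eta)_+$ thus have Lipschitz constant less than $1$. Proposition \ref{unique}, applied to the families $tv$, shows that $a$ is standard near $q$ for masses less than $2\mu$.

Apply Lemma \ref{models} below $(u-\mu/2)_+$ to obtain a model $a^\xi$. Then $d=a-a^\xi$ obeys Lemma \ref{linear} on a compact neighbourhood $N$ of $q$. We claim that there are $\eta>0$ and a smaller neighbourhood $N'$ with the following property. Every $(b,\gamma)\in D(u)$ with $b\in N'$ can be joined, in $D(u)$ over $N$, to a pair with $F_\gamma<-\eta$ or with mass less than $\mu$. If $n(\gamma)\neq0$, the path crosses the $\delta$-wall at most once, and towards the inner side. There are three cases.

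\emph{$n(\gamma)\neq0$.} By \eqref{Y}, $|dZ_\gamma|^2_g\geq-c\log|z|$, uniformly in $\gamma$. Since $g\geq ch$, the $g$-gradient of $u$ is bounded. Follow the downward $g$-gradient flow of $|Z_\gamma|$. It preserves the phase $\theta$, and near $q$ it decreases $F_\gamma$ by at least $1$ per unit of $g$-length. Along it $\im(e^{-i\theta}z)$ changes at the constant rate $\langle\delta,\gamma\rangle$. So it meets the $\delta$-wall at most once, in the stated direction. If it meets the wall at a point of $\Delta$, we pass to the inner side by a small detour.

\emph{$Z_\gamma$ holomorphic at $q$, with $dZ_\gamma$ large.} For all but finitely many $dZ_\gamma$, the downward $h$-gradient flow of $|Z_\gamma|$ decreases $F_\gamma$ by at least $1$ per unit of length throughout $N$.

\emph{$Z_\gamma$ holomorphic at $q$, with $dZ_\gamma$ in a finite set.} The relevant charges lie in a compact subset of $\overline\Gamma$, so it suffices to treat those near a fixed $\gamma_0$. There is nothing to prove unless $Z_{\gamma_0}(q)\neq0$ and $F_{\gamma_0}(q)=0$. If $dF_{\gamma_0}(q)\neq0$, move a fixed distance in a direction of descent. Otherwise move a fixed distance along a line parallel to the plane of concavity, in a direction in which $F_\gamma$ does not increase. In both cases $F_\gamma$ drops by a fixed amount.

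This proves the claim. Below $(u-\eta)_+$ and over $N$, only finitely many charges have $d\neq0$ on unaligned pairs, and only finitely many multiples of $\delta$ have $d\neq0$. By the claim and Lemma \ref{linear}, the same holds on $D(u)$ over $N'$. Those among these charges with $Z_\gamma(q)=0$ have mass less than $\mu$ near $q$, where $d=0$.
\end{proof}

\begin{proposition}\label{exist}
For an admissible family, every structure below $u_0$ extends uniquely to a structure below $u_1$.
\end{proposition}

\begin{proof}
By Proposition \ref{unique} the extensions below the various $u_t$ are compatible. By Lemma \ref{closed} there is a largest $t$ for which an extension $a$ exists. By Lemma \ref{boundary}, at each point of $C$ it has a unique germ of extension below $u_t+\eta$, with $\eta$ small. These germs form a section of a sheaf over the compact set $C$. They therefore come from one extension, with one $\eta$, on a neighbourhood of $C$. If $t<1$, we restrict it below $u_{t'}$ for some $t'>t$ and glue it to $a$ on $U\setminus C$. This contradicts the choice of $t$.
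\end{proof}

\section{Removing the singular strata}\label{strata}

Let $\scL$ be the sheaf of \emph{light spectra} on $B$. A germ at $p$ is a structure below some positive constant on $U\setminus S$, where $U$ is a neighbourhood of $p$. Two germs are equal if they agree after shrinking both $U$ and the constant. A section over a compact set is represented by a structure below one constant near that set. For $p\in B'$ the stalk $\scL_p$ consists of the standard structure. We shall show that every stalk is a single point.

\subsection{A Hartogs lemma}

\begin{lemma}\label{levi}
Let $u$ be smooth, independent of the phase, and positive at $q$. If the Levi form of $\log u$ at $q$ has a positive eigenvalue, then $u$ is weakly admissible at $q$. If it has two, then $u$ is admissible at $q$.
\end{lemma}

\begin{proof}
At a critical zero of $F_\gamma$, its Hessian is a positive multiple of that of $\log|Z_\gamma|-\log u$. The first term is pluriharmonic. If the Levi form of a function is negative on a complex $k$-plane, then its real Hessian has at least $k$ negative eigenvalues.
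\end{proof}

\begin{lemma}\label{hartogs}
Let $E\subset S$ be closed and $p\in E$. Let $\psi$ be a smooth function near $p$ with $\psi(p)=0$ and $\psi<0$ on $E\setminus\{p\}$.
\begin{enumerate}
\item If the Levi form of $\psi$ at $p$ has two positive eigenvalues, then two sections of $\scL$ near $p$ which agree off $E$ agree at $p$.
\item If it has three, and $\scL$ has a section near $p$ off $E$, then $\scL_p\neq\varnothing$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U$ be a small ball about $p$, in which $S$ is the zero set of a holomorphic map $f$ with $|f|<1$. Let $0\leq\beta\leq1$ be a bump function in $U$, equal to $1$ near $p$. For small $\eta>0$ the functions
\[
\psi_t=\psi+\eta-2\eta(1-t)\beta,\qquad 0\leq t\leq1,
\]
still have two, respectively three, positive Levi eigenvalues. Moreover $\psi_0<0$ on $E\cap\overline U$, and $\psi_1(p)=\eta$.

The compact set $\{\psi_0\geq0\}\cap\overline U$ misses $E$. In (2) the given section is represented near this set by a structure below a constant $m$. In (1) we choose $m$ so that both sections are defined below $m$ on $U$ and agree near this set.

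Let $\chi:\RR\to[0,1)$ be smooth, zero on $(-\infty,0]$, with $\chi'>0$ on $(0,\infty)$. For $k\geq1$ put
\[
u_t=m\,\chi\big(\psi_t+k^{-1}\log|f|\big).
\]
This is independent of $t$ outside a compact subset of $U\setminus S$. The function $\log|f|$ is psh, and composing with $\log\chi$ destroys at most one positive Levi eigenvalue. By Lemma \ref{levi} the family is weakly admissible in (1) and admissible in (2). Apply Proposition \ref{unique} or \ref{exist}. In (2) the results for different $k$ are compatible, by Proposition \ref{unique}. As $k\to\infty$ the weights $u_1$ increase to $m\chi(\psi_1)$, locally uniformly on $U\setminus S$. This limit is bounded below by a positive constant near $p$.
\end{proof}

\subsection{Codimension two}

\begin{proposition}\label{two}
Let $\Sigma$ be a connected component of the smooth locus of $S$, of codimension two in $B$. Then $\scL_p\neq\varnothing$ for some $p\in\Sigma$.
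\end{proposition}

\begin{proof}
\emph{Step 1: transverse slices.} We may replace $\Sigma$ by any non-empty open subset. Choose a ball $U$ with $S\cap U=\Sigma$ which carries a central charge $Z$. By constructibility we may assume that the space $I$ of flat sections of $V$ over $U\cap B^0$ is also the space of germs of flat sections at each point of $\Sigma$. We may assume that $\zeta:\Sigma\to I_\CC$ is holomorphic, since in a chart the limit of $Z$ is holomorphic along each coordinate stratum. Then $\varphi^{p'}_\theta(b)$ is continuous in $(p',\theta,b)$. By Lemma \ref{positive} and Baire's theorem we may further assume that
\begin{equation}\label{uniform}
\varphi^{p'}_\theta(b)\geq|b-p'|^N\qquad\text{for all }p'\in\Sigma,\ b\in U\text{ and }\theta .
\end{equation}

Fix $p\in\Sigma$. The restriction $K|_\Sigma=\omega(\re\zeta,\im\zeta)$ is strictly psh. So $I_0=\re d\zeta(T_p\Sigma)$ is a symplectic subspace of $V$ of dimension $2r-4$, contained in $I$. For each $\theta$ the map $\im(e^{-i\theta}d\zeta)$ is an isomorphism from $T_p\Sigma$ to $I_0$. Let $\Pi:V\to I_0$ be the $\omega$-orthogonal projection. The map $\Pi Z$ is holomorphic on $U$ and equals $\Pi\zeta$ on $\Sigma$. For $b$ near $p$, the equation
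\[
\im\big(e^{-i\theta}\,\Pi(Z(b)-\zeta(R))\big)=0
\]
therefore defines a smooth retraction $R=R(b,\theta)\in\Sigma$.

\emph{Step 2: the weights.} Let $\Gamma'$ consist of the charges in $\Gamma$ of the form $Z(\alpha)$, with $\alpha\in\Lambda$ annihilated by $I$. It contains the vanishing charges, because their differentials span the images of the logarithms of the monodromies. So $\Gamma'$ is a system of charges on $U$, and $\overline{\Gamma'}=\Gamma'$. Its elements do not change when $Z$ is replaced by $Z^{p'}$.

Fix a bump function $\beta$ on $\Sigma$, of small support and equal to $1$ near $p$, and a small $\eta_0>0$. For a smooth function $\chi\geq0$ with compact support in $(0,\eta_0)$ put
\[
u(b,\theta)=\beta(R)\ \chi\big(\varphi^R_\theta(b)\big)\ K^R(b),\qquad R=R(b,\theta).
\]
By \eqref{uniform} and \eqref{rho}, this is a $C^1$ weight with compact support in $U\setminus\Sigma$. We claim that it is admissible for $\Gamma'$.

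Granting this, Proposition \ref{exist} for the family $tu$ gives a unique structure below $u$. Let $\chi$ increase to infinity on $(0,\eta_0/2]$. The resulting structures are compatible, and give a structure for all masses on $U'\setminus\Sigma$, for some neighbourhood $U'$ of $p$. Extending it by zero from $\Gamma'$ to $\Gamma$, we obtain an element of $\scL_p$.

\emph{Step 3: critical points.} Let $\gamma\in\Gamma'$, with $Z_\gamma(q)\neq0$, $F_\gamma(q)=0$ and $dF_\gamma(q)=0$. Fix $\theta=\arg Z_\gamma(q)$ and $p'=R(q,\theta)$. Write $e^{-i\theta}Z^{p'}=y+ix$, $K=K^{p'}$, $\varphi=\varphi^{p'}_\theta$ and $k(\varphi)=\beta(p')\chi(\varphi)$. Let $\gamma^\sharp\in V$ be the vector for which $\omega(\,\cdot\,,\gamma^\sharp)$ is evaluation on $dZ_\gamma$, and put $y_\gamma=\omega(y,\gamma^\sharp)$. In the coordinates $x$ consider the linear subspace
\[
H=\{\Pi x=0,\ \omega(x,\gamma^\sharp)=0\}.
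\]
It has dimension at least three. It contains $\gamma^\sharp$, since $I$ annihilates $dZ_\gamma$. Along $H$ the phase of $\gamma$ and the point $R$ are constant, so that
\[
F_\gamma=y_\gamma-k(\varphi)K\qquad\text{on }H .
\]

Consider the $g$-gradients $v=\grad y_\gamma$ and $e=\grad(K-\varphi)$. From $g=\omega(dy,dx)$ and $d\varphi=\omega(y,dx)$ we get
\[
dx(v)=\gamma^\sharp,\qquad dx(e)=x,\qquad d\varphi(v)=y_\gamma,\qquad d\varphi(e)=K .
\]
Both fields extend continuously to nodal points. Whether $q$ is regular or nodal, they preserve the phase of $\gamma$ and the point $R$ to first order at $q$. Put $\vartheta=dy_\gamma-k\,d(K-\varphi)$ at $q$. For $w$ in the span of $v$ and $e$ we then have
\[
0=dF_\gamma(w)=\vartheta(w)-(k+k'K)\,d\varphi(w).
\]
Take first $w=g^{-1}\vartheta=v-ke$. Since $d\varphi(w)=F_\gamma(q)=0$, we get $g^{-1}(\vartheta,\vartheta)=0$. As $g^{-1}$ is semi-definite, $v=ke$, and therefore $\vartheta(e)=0$. Now take $w=e$. Since $K(q)>0$, we conclude that
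\begin{equation}\label{critical}
v=ke,\qquad k'K=-k<0\qquad\text{at }q.
\end{equation}

\emph{Step 4: concavity.} Suppose that $q$ is regular, with coordinate $x_0$. By \eqref{critical}, $\gamma^\sharp=kx_0$. The set $H\cap\{\varphi=\varphi(q)\}$ is a manifold of dimension at least two, because $d\varphi(e)\neq0$. On it, Taylor's formula for $\varphi$ gives
\[
F_\gamma=k\,\omega(y,x_0-x)=k\,d\varphi_x(x_0-x)=-\frac k2|x-x_0|_g^2+o(|x-x_0|^2).
\]
So the Hessian of $F_\gamma$ is negative on a $2$-plane.

Suppose that $q$ is nodal. By \eqref{rho}, $F_{\gamma+c}(b)$ is a smooth function of $b$, $c$ and $\varrho(b)$. By \eqref{critical}, its derivative with respect to $\varrho$ at $b=q$, $c=0$ is
\[
-k-\tfrac12k'K=-\tfrac12k<0 .
\]
The Hessian of $\varrho$ in the $z$-plane is $-\frac{\kappa}{\pi}\log|z|\cdot\mathrm{Id}+O(1)$, and all other contributions to the Hessian of $F_{\gamma+c}$ are bounded. So these $C^1$ functions are uniformly strongly concave on the $z$-discs near $q$. This proves the claim.
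\end{proof}

\subsection{The light spectrum}

\begin{proposition}\label{light}
Every stalk of $\scL$ is a single point.
\end{proposition}

\begin{proof}
Stratify $S$ by connected complex submanifolds, so that the union $S_j$ of the strata of dimension $\leq j$ is analytic. Given a non-empty closed set $E\subset S$, let $\Sigma$ be a stratum of largest dimension which meets it. Near $E\cap\Sigma$ we have $E\subset\Sigma$. We use local coordinates $(w,t)$ with $\Sigma=\{w=0\}$.

First let $E$ be the set where two local sections of $\scL$ differ, and suppose it is not empty. Lemma \ref{hartogs}(1) with $\psi=|w|^2-|t|^2$, centred at a point of $E\cap\Sigma$, gives a contradiction. So each stalk has at most one point.

Now let $E$ be the set where the stalk is empty. It is closed, and $\scL$ has a section on its complement. If $\Sigma$ has codimension at least three, the same $\psi$ contradicts Lemma \ref{hartogs}(2). If it has codimension two, then $\Sigma\not\subset E$, by Proposition \ref{two} applied near a point of $\Sigma$. We can therefore find a coordinate ball $\{|t|<\rho\}$ in $\Sigma\setminus E$ whose closure meets $E$ in exactly one point $p$. For large $s$ the function
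\[
\psi=|w|^2+e^{-s|t|^2}-e^{-s\rho^2}
\]
has three positive Levi eigenvalues at $p$, and it is negative on $E\setminus\{p\}$. This again contradicts Lemma \ref{hartogs}(2).
\end{proof}

\section{Proof of Theorems A and B}\label{proof}

\subsection{From light to heavy charges}
Away from $S$, a slowly varying weight is admissible because the $F_\gamma$ have no critical points. Near $S$ we correct it by means of the next lemma.

\begin{lemma}\label{correction}
Let $C\subset B$ be compact and let $s>0$. There are smooth functions $\psi$ on $B$, arbitrarily small in $C^1$, whose Levi form at each point of $S\cap C$ exceeds $sh$ on some complex $2$-plane.
\end{lemma}

\begin{proof}
Suppose that $\psi$ has this property on $S_{j-1}\cap C$, and hence on an open neighbourhood $O$ of that set. Let $f=\sum\beta_i|f_i|^2$, where the $f_i$ are local systems of generators for the ideal of $S_j$, and the $\beta_i$ are finitely many bump functions whose sum is positive on $C$. The Levi form of $f$ is semi-positive on $S_j$. On the compact set $(S_j\cap C)\setminus O$ it has rank at least two. Add $s'\eta^2\arctan(f/\eta^2)$ to $\psi$, with $s'$ large. Along $S_j$ this adds $s'$ times the Levi form of $f$, which gives the property on $S_j\cap C$. The added term is $O(\eta)$ in $C^1$, because $|df|=O(\sqrt f)$. Now use induction on $j$.
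\end{proof}

\begin{proposition}\label{heavy}
Let $v\geq0$ be a smooth function on $B$ with compact support and $|dv|_h\leq1/100$. There is a structure below $v/3$ on $B'$. Any two structures below the constant $8\max v$ near $\supp v$ agree below $v/3$.
\end{proposition}

\begin{proof}
Let $U$ be a small relatively compact neighbourhood of $\supp v$. By Proposition \ref{light}, for small $m>0$ there is a structure below $3m$ on $U\setminus S$, and two given structures agree below $3m$ there.

By \cite[Lemma 5]{demailly} there is a function $\ell\leq0$ near $\overline U$ which is smooth off $S$, tends to $-\infty$ along $S$, and has Levi form bounded below. Let $\widetilde\max$ be a regularised maximum. It is smooth, convex and non-decreasing, commutes with adding constants, lies between $\max$ and $\max+1$, and equals $\max$ when the arguments differ by at least $1$. Define
\[
\log u_t=\psi+\widetilde\max\big(\log m,\ \log(tv)+\ell/k\big),\qquad 0\leq t\leq1,
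\]
where $|\psi|\leq1$ and $k\geq1$ are to be chosen. Then $u_0=me^\psi$, and $u_t=u_0$ outside the set $\{tve^{\ell/k}\geq m/e\}$, which is compact in $U\setminus S$.

On this set $v\geq m/e$. Hence the Levi form of the $\widetilde\max$ term is bounded below, independently of $t$ and $k$. Choose $\psi$ by Lemma \ref{correction} so that $\log u_t$ has two positive Levi eigenvalues on a neighbourhood $O$ of $S\cap\overline U$, independent of $t$ and $k$. By Lemma \ref{levi}, $u_t$ is admissible on $O$. Outside $O$ we have
\[
|du_t|\leq e^3\big(|dv|+(m+v)|d\psi|+v|d\ell|/k\big)<1,
\]
if $\psi$ is small in $C^1$ and $k$ is large. By (C) no $F_\gamma$ has a critical point there. So the family is admissible.

Apply Propositions \ref{exist} and \ref{unique}, noting that $u_1\leq8\max v$. The results for different $k$ are compatible. As $k\to\infty$ the weights $u_1$ increase, locally uniformly on $U\setminus S$, to a weight greater than $v/3$.
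\end{proof}

\subsection{Proof of Theorem A}
Since $h$ is complete, we can choose functions $v_1,v_2,\dots$ as in Proposition \ref{heavy}, tending to infinity locally uniformly, with $v_j/3>8\max v_i$ near $\supp v_i$ for $j>i$. Let $a^j$ be a structure below $v_j/3$. All the $a^j$ with $j>i$ agree below $v_i/3$. They therefore converge to a wall-crossing structure $a$. Any other wall-crossing structure agrees with $a$ below every $v_i/3$, and so equals $a$.

\emph{The support property.} Let $N\subset B^0$ be a closed ball. On $N$ we have $a=0$ for masses less than some $\mu>0$. Let $\beta$ be a bump function supported inside $N$, and let $l$ be a flat linear form on $\Lambda_\RR$. For large $C$, every function
\[
G_\gamma=C|Z_\gamma|-\beta\,l(dZ_\gamma)
\]
decreases along the downward gradient flow of $|Z_\gamma|$. Suppose that some pair has $a\neq0$ and $G_\gamma<0$. Choose such a pair with mass within $\mu/2$ of the infimum, and follow the flow. It stays in $\{\beta>0\}$, and its mass falls below $\mu$. So it reaches a point where $a(\gamma)$ is not locally constant. By (W3), $\gamma$ is there a sum of at least two charges of the same phase, each having $a\neq0$ at points arbitrarily near. Since $G$ is additive on such a sum, one of them has $G<0$. Its mass is smaller by at least $\mu$, which is a contradiction. Thus $\beta\,l(dZ_\gamma)\leq C|Z_\gamma|$ wherever $a\neq0$, as required.

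\emph{Integrality.} Let $\eps=-1$. We use the following theorem (\cite[Section 6]{ks11}; see also \cite{reineke}). If the indices $\Omega$ of an ordered product are integers for one generic central charge, then they are integers for every other. Call a structure integral if its indices are integers at all points where no two non-proportional charges that occur in it have the same phase.

Suppose that a model is integral below $u$ near $q$. For the charges with $F_\gamma(q)=0$, split $\Omega(\gamma)$ at a general point into an integer and a fractional part. Under wall-crossing the integral data remain integral, by the theorem just quoted. The fractional parts obey the rule of Lemma \ref{linear}, whose coefficients are integers. So the proof of Lemma \ref{boundary}(1) applies with $d$ replaced by $\Omega$ modulo $\ZZ$. If $u$ is weakly admissible, the model is therefore integral below $u+\eta$ near $q$.

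The proofs of Proposition \ref{unique}, of Lemma \ref{hartogs}(1), and of uniqueness in Propositions \ref{light} and \ref{heavy} use agreement of two structures only through Lemma \ref{boundary}(1) and its local nature. They thus propagate integrality in the same way. The standard structure has $\Omega(\pm\delta)=\kappa$ and no other indices, so it is integral. Hence $a$ is integral. \qed

\subsection{Two criteria}
Consider a polarised family of abelian varieties over the complement of a proper analytic subset of a manifold. Suppose that its bundle of Lie algebras extends to a vector bundle $\mathcal E$ on the whole manifold. We say that $\mathcal E$ is \emph{bounded} if its local holomorphic sections have locally bounded Hodge norm.

\begin{lemma}\label{bounded}
If $\mathcal E$ is bounded, then the non-zero periods are locally bounded away from the zero section of $\mathcal E$.
\end{lemma}

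\begin{proof}
Work in a chart, and use the first half of the frame of Section \ref{charts} as a basis of the Lie algebra. A holomorphic section of $\mathcal E$ has coordinates $w$ with $w^*Y^{-1}w$ bounded. By \eqref{Y}, $w$ has logarithmic growth, so it is holomorphic. A non-zero period has coordinates $m+\tau n$, with $m$ and $n$ in a fixed lattice of $\QQ^r$. These are bounded away from zero, since $Y\geq c$.
\end{proof}

\begin{lemma}\label{criterion}
Let $\Lambda$ be given off a proper analytic subset of $B$, with $T^\vee B$ bounded. Suppose that along each divisorial component, outside a proper analytic subset, the monodromy is unipotent and $dA_1\wedge\dots\wedge dA_r$ is holomorphic. Then $\Lambda$ extends generically across the components with trivial monodromy, and \textup{(N)} holds along the others.
\end{lemma}

\begin{proof}
Take the identity as a chart, with the component given by $t_1=0$. By the previous proof the $dt_j$ are holomorphic combinations of the $dA_i$. By hypothesis the determinant of this matrix is a unit. So the $A_i$ are holomorphic coordinates. Since $\tau\,dA$ is closed, $N_1dA$ restricts to zero on $\{t_1=0\}$, and $N_1$ has rank at most one. If $N_1=0$, then $\tau$ and $\Lambda$ extend. Otherwise a rational change of frame makes $dA_1$ primitive and $N_1=\kappa E_{11}$, and we can choose $A_1$ to vanish on $\{t_1=0\}$.
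\end{proof}

\subsection{Proof of Theorem B}
\emph{The generalised Hitchin system.} We follow the description in \cite{bd}. Let $L=K_X(D)$, let $\chi:\ft\to\ft/W$ be the adjoint quotient, and let $d_i$ be the degrees of its components. Put
\[
\cB=\bigoplus_iH^0(X,L^{d_i})\ \supset\ \cB_0=\bigoplus_iH^0(X,L^{d_i}(-D)).
\]
The base of the leaf is the affine space $B=o+\cB_0$. Let $\widetilde X_b$ be the cameral curve $\{\chi(\lambda)=b\}$, where $\lambda$ is the tautological $\ft$-valued form. If $\widetilde X_b$ is smooth and unramified over $D$, the equation $d\chi_\lambda(\dot\lambda)=\dot b$ identifies $\cB_0$ with $H^0(\widetilde X_b,\ft\otimes K)^W$. The metric $g$ is a multiple of the $L^2$-norm of $\dot\lambda$. Up to scale and commensurability, which do not affect our three conditions, the periods are the forms $\dot b\mapsto\int_c\dot\lambda$. Here $c$ is a cycle with coefficients in the character lattice.

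On a fixed disc in $X\setminus D$, the form $\lambda$ is bounded, locally uniformly in $b\in\cB$. Hence $|\dot b|\leq C\|\dot\lambda\|_{L^2}$, and the trivial bundle $\cB\times\cB_0^\vee$ is bounded over the whole of $\cB$. Let $\rho$ be a positive smooth function on $\cB\setminus0$, homogeneous of degree one for the $\CC^\times$-action with weights $d_i$. By Lemma \ref{bounded} the periods are uniformly bounded below on $\{\rho\leq1\}$. They have weight one. So they are uniformly bounded below in a metric equal to $\sum\rho^{2-2d_i}|db_i|^2$ for $\rho\geq1$. This metric is complete, as $d\rho$ is bounded in it. This proves (C).

If $D=0$, the class of $\lambda$ is a global central charge. If $D>0$, the curves $\widetilde X_b$ with $b\in B$ are reduced and are \'etale over $X$ near $D$. The residues of $\lambda$ at the preimage $\widetilde D$ of $D$ do not depend on $b$. Fix $b_0\in B$. The first cohomology of $\widetilde X_{b_0}\setminus\widetilde D$ surjects onto that of its normalisation, where $\lambda$ defines a class. So there is a class in $H^1(\widetilde X_{b_0}\setminus\widetilde D,\ft)^W$ with the same residues as $\lambda$. It extends to a flat section near $b_0$. Subtracting this section from the class of $\lambda$ gives a central charge. This proves (Z).

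It remains to prove (N). Since $\deg L\geq3$, each $L^{d_i}(-D)=K_X\otimes L^{d_i-1}$ is very ample. Let $l=\dim\ft$. Away from $D$ and in local trivialisations, the universal cameral curve $\cX$ therefore maps submersively to $\ft\times\CC^l$ by $(b,x,\lambda)\mapsto(\lambda,b'(x))$. The critical scheme of $\cX\to B$ is the preimage of the scheme
\[
\{(\lambda,w):\ \operatorname{rank}(d\chi_\lambda,w)<l\}.
\]
The corank of $d\chi_\lambda$ is the codimension of the intersection of the root hyperplanes through $\lambda$. So this scheme has codimension at least two, and its components of codimension two are of two kinds. Over a root hyperplane, $\chi$ is transversally $\lambda_1\mapsto\lambda_1^2$, and the ideal is $(\lambda_1,w_1)$. Over a stratum of codimension two, $\chi$ is transversally $(\lambda_1\lambda_2,\lambda_1^m+\lambda_2^m)$, and for general $w$ the ideal is
\[
(w_2\lambda_2-mw_1\lambda_1^{m-1},\ w_2\lambda_1-mw_1\lambda_2^{m-1})=(\lambda_1,\lambda_2).
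\]
In both cases the component is generically reduced, and the matrix has generic corank one along it.

By generic smoothness, the critical scheme is finite and unramified over a general point $b$ of any divisor in $B$. The singularities of $\widetilde X_b$ are then planar with reduced Jacobian scheme, that is, nodes. So the monodromy is unipotent. Invariant cycles can be moved off the nodes, so the $dA_i$ are holomorphic. Lemma \ref{criterion} gives (N).

\emph{Lagrangian fibrations.} Let $\sigma$ be the symplectic form. Locally over $B$, choose a K\"ahler form on $M$ in the class of the polarisation. The flat K\"ahler form on a smooth fibre is its average under translations. So $|df|_g^2$ is, up to a constant, the mean over the fibre of the squared length of the Hamiltonian field of $f\circ\pi$. As $\pi$ is proper, $T^\vee B$ is bounded. The fibre integral of $\sigma^r\wedge\overline\sigma^r$ is a constant multiple of $\det Y\,|dA_1\wedge\dots\wedge dA_r|^2$, and it is locally integrable. So $dA_1\wedge\dots\wedge dA_r$ is holomorphic, and Lemma \ref{criterion} gives (N).

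For any fibre $M_p$, the class of $\sigma$ lies in $F^2H^2(M_p,\CC)$ and vanishes on a resolution of $M_p$. It thus lies in $F^2\cap W_1=0$. Hence $\sigma$ is exact near $M_p$, and the periods of a primitive give (Z).

If $B$ is compact, (C) follows from Lemma \ref{bounded}. If $B=\CC^r$ has weights $d_i$ and $\sigma$ has weight $d$, it follows as above, using the metric $\sum\rho^{2d-2d_i}|db_i|^2$. \qed

\end{document}
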